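\documentclass[12pt]{article}
\usepackage[cm]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\Null}{\mathrm{Null}}
\newcommand{\PP}{\mathbb{P}}

\begin{document}

\begin{center}
{\large\bf Compactness of polarized K\"ahler manifolds with bounded scalar curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We extend the compactness theory of K\"ahler-Einstein metrics and K\"ahler-Ricci solitons to K\"ahler metrics of constant, or merely bounded, scalar curvature, in every dimension and with no hypothesis on the Ricci curvature. Polarized K\"ahler manifolds with bounded scalar curvature, volume and Sobolev constant subconverge in the Gromov-Hausdorff topology to a space which is regular outside a set of real codimension four. The regular part is a Zariski open subset of a projective variety with log terminal singularities, and this variety is a flat limit of the manifolds.
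\end{abstract}

\section{Introduction}

Gromov-Hausdorff limits of canonical metrics are expected to compactify moduli spaces of polarized varieties. A polarized K\"ahler manifold $(X,L,\omega)$ consists of a connected projective manifold $X$, an ample line bundle $L$, and a K\"ahler form $\omega\in2\pi c_1(L)$. For a general polarization, the canonical metrics are those of constant scalar curvature,
\begin{equation}\label{csck}
R(\omega)=\text{constant},
\end{equation}
or more generally the extremal metrics, for which $\nabla^{1,0}R$ is holomorphic.

Degenerations are well understood when the Ricci tensor is controlled. Donaldson-Sun \cite{DS} proved that non-collapsed limits of polarized manifolds with bounded Ricci curvature are normal projective varieties, and Liu-Sz\'ekelyhidi \cite{LS} showed that a lower Ricci bound suffices. K\"ahler-Ricci solitons on Fano manifolds were treated by Phong-Song-Sturm \cite{PSS} and Guo-Phong-Song-Sturm \cite{GPSS}. There non-collapsing comes from a lower bound on Perelman's $\mu$-functional, and the soliton equation replaces the Ricci bound. Uniform estimates for noncompact shrinking solitons were obtained recently in \cite{Zh,LZ}.

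Equation \eqref{csck} controls only the trace of the Ricci tensor, so neither Cheeger-Colding theory nor the usual H\"ormander estimate for powers of $L$ applies. Orbifold compactness is known in complex dimension two, and in dimension $n$ under a bound for $\int|Rm|^n$, by work of Anderson \cite{An}, Tian-Viaclovsky \cite{TV} and Chen-Weber \cite{CWe}. The estimates of Chen-Cheng \cite{CC} hold on a fixed manifold, and those of Pan-T\^o-Trusiani \cite{PTT} in a family whose log terminal central fibre is given in advance. Our aim is a compactness theorem which assumes nothing about curvature beyond the scalar curvature.

\begin{definition}
Let $\mathcal K(n,A)$ be the set of polarized K\"ahler manifolds $(X,L,\omega)$ of complex dimension $n\ge2$ such that
$$|R|\le A,\qquad L^n\le A,\qquad \|u\|^2_{L^{2n/(n-1)}}\le A\int_X(|\nabla u|^2+u^2)\,dV\quad\text{for all }u\in C^\infty(X).$$
\end{definition}

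When $R$ is bounded, the Sobolev inequality is equivalent to a lower bound for $\mu(g,\tau)$, $0<\tau\le1$. For a nef $\mathbb Q$-line bundle $L_Y$ on a projective variety, the null locus $\Null(L_Y)$ is the union of the positive-dimensional subvarieties $V$ with $L_Y^{\dim V}\cdot V=0$. It is a proper Zariski closed set if $L_Y$ is big. Our main result is the following.

\begin{theorem}\label{main1}
Every sequence $(X_i,L_i,\omega_i)$ in $\mathcal K(n,A)$ has a subsequence converging in the Gromov-Hausdorff topology to a compact length space $Z$, which contains a closed set $\Sigma$ with these properties.
\begin{enumerate}
\item The Minkowski dimension of $\Sigma$ is at most $2n-4$.
\item $Z\setminus\Sigma$ is a K\"ahler manifold, on which the metrics converge in $C^{1,\alpha}_{loc}$ for all $\alpha<1$. If the $\omega_i$ have constant scalar curvature, or are extremal, then the convergence is smooth and the limit has the same property.
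\item There are embeddings $X_i\subset\PP^N$ converging in the Hilbert scheme to a normal projective variety $Y$ with log terminal singularities, and the $L_i$ specialize to a nef and big $\mathbb Q$-line bundle $L_Y$. There is a continuous surjection $\pi:Y\to Z$ which maps $Y\setminus\Null(L_Y)$ homeomorphically onto an open set, and $Y_{reg}\setminus\Null(L_Y)$ biholomorphically onto $Z\setminus\Sigma$. The limit metric extends to a closed positive current in $2\pi c_1(L_Y)$ with bounded local potentials.
\end{enumerate}
\end{theorem}

To our knowledge, for $n\ge3$ it was not known that a non-collapsed limit of solutions of \eqref{csck} has any smooth point. The theorem differs from its K\"ahler-Einstein model in two respects. The bundle $L_Y$ is not claimed to be ample, and we do not describe $\pi$ on its null locus. We also do not prove that $Z$ is the metric completion of $Z\setminus\Sigma$. The first issue disappears on Fano manifolds.

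\begin{corollary}\label{fano}
If $L_i=-K_{X_i}$ in Theorem \ref{main1}, then $Y$ is a $\mathbb Q$-Fano variety, $\pi$ is a homeomorphism, and $\Sigma$ is the algebraic singular set.
\end{corollary}

By \cite{GPSS}, all K\"ahler-Ricci solitons on Fano $n$-folds lie in a single class $\mathcal K(n,A)$. Thus the algebraic structure of their limits depends only on these bounds.

The proof regularizes the metrics by the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\partial_t\omega(t)=-\Ric(\omega(t)),\qquad\omega(0)=\omega.
\end{equation}
It rests on the following estimate, which needs neither a volume bound nor an upper bound for $R$.

\begin{theorem}\label{main2}
Let $(X,L,\omega)$ be a polarized K\"ahler manifold with $R\ge-A$ and $\mu(g,\tau)\ge-A$ for $0<\tau\le1$. There are positive constants $t_0,C$ and a positive integer $k_0$, depending only on $n$ and $A$, such that the flow \eqref{krf} satisfies
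$$|R|\le C/t\qquad\text{on }X\times(0,t_0].$$
Moreover, for all integers $q\ge1/t_0$ and $l\ge1$, the Bergman function of $lk_0(qL+K_X)$ with respect to $\omega(1/q)$ lies between $C^{-1}(lq)^n$ and $C(lq)^n$.
\end{theorem}

Partial $C^0$-estimates along the Fano flow are due to Jiang \cite{J} in low dimensions and to Chen-Wang \cite{CWa}. Jian-Song \cite{JS} proved scalar curvature and local partial $C^0$-estimates at the singular time of a given flow, and Hallgren-Zhang \cite{HZ} studied the complex geometry of singular shrinking solitons. Here the difficulty is uniformity in the initial data.

There are two new points in the proof of Theorem \ref{main2}. First, holomorphic sections of $aL+bK_X$ satisfy a gradient estimate at the time $b/a$ with no upper bound on curvature. Second, at the scale $\sqrt t$ the bundle $L$ is almost flat. This allows us to factor a peak section into sections belonging to two different times, and the factorization bounds the time integral of $R$. We then return to $t=0$ by integral estimates modelled on \cite{CC}. Section 4 records what remains of Theorem \ref{main1} under a lower scalar curvature bound alone.

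\section{Proof of Theorem \ref{main2}}

We take $g=2\omega(\cdot,J\cdot)$. Then $\Delta=\tr_\omega\ddbar$, $R=\tr_\omega\Ric$, and \eqref{krf} is the Ricci flow. Norms of forms are computed with $\omega$. We write $K=K_X$ and $\Box=\partial_t-\Delta$. Unless indicated otherwise, $c$ and $C$ are positive constants depending only on $n$ and $A$.

By Mori's cone theorem $K+(n+1)L$ is nef, so the flow exists for $t<1/(n+1)$ \cite{TZ}. Since $\Box R=|\Ric|^2$, the bound $R\ge-A$ is preserved. Given a base point $(x,t_*)$, put $\tau=t_*-t$ and let $d\nu_\tau=(4\pi\tau)^{-n}e^{-f}dV_t$ be the conjugate heat kernel measure. For smooth $w$,
\begin{equation}\label{duh}
w(x,t_*)=\int w\,d\nu_\sigma+\int_0^\sigma\!\!\int\Box w\,d\nu_\tau\,d\tau .
\end{equation}
The Nash entropy $\mathcal N(\tau)=\int f\,d\nu_\tau-n$ is monotone and takes values in $[-A,0]$ \cite{P}. By \cite[Sections 5 and 7]{B2},
\begin{equation}\label{heat}
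d\nu_\tau\le C\tau^{-n}dV_t,\qquad\int R\,d\nu_\tau\le n/\tau .
\end{equation}
Taking $w=\tau^2R$ in \eqref{duh} therefore gives
\begin{equation}\label{ric}
\int_0^\sigma\!\!\int\tau^2|\Ric|^2d\nu_\tau\,d\tau\le C\sigma .
\end{equation}

Let $h$ be a metric on $L$ with curvature $\omega(0)$, and set $G(x,t)=\int_0^t t'R(x,t')\,dt'$. Since $\partial_t\Ric=\ddbar R$, the metric $he^{-G}$ has curvature
\begin{equation}\label{G}
\omega(0)+\ddbar G=\omega(t)+t\,\Ric(\omega(t)).
\end{equation}
Together with the metric on $K$ given by $g(t)$, it induces a norm $|\cdot|_t$ on every bundle $aL+bK$. These norms are multiplicative. If $a,b>0$ and $t_*=b/a$, then the curvature $\Theta$ and the time derivative of this norm are
\begin{equation}\label{norm}
\Theta=a(\omega-\tau\Ric),\qquad\partial_t\log|s|_t^2=a\tau R .
\end{equation}
For sections of $aL+bK$ we put $\hat t=t_*-1/a$ and
$$|s|=|s|_{t_*},\qquad\|s\|_\infty=\sup_X|s|,\qquad\|s\|^2=a^n\int_X|s|^2_{\hat t}\,dV_{\hat t}.$$

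\begin{lemma}\label{sec}
Let $a,b$ be positive integers with $t_*=b/a\le1/(n+2)$, and let $s\in H^0(X,aL+bK)$.
\begin{enumerate}
\item $|s|_t^2\le e^{aA\tau^2/2}|s|^2$ for all $t$, and $\|s\|_\infty\le C\|s\|$.
\item $|\nabla s|^2\le Ca\|s\|_\infty^2$ at time $t_*$.
\item $|s|^2(x)\ge\int|s|_t^2\,d\nu_\tau-Ca\tau\|s\|_\infty^2$ for $0<\tau\le1/a$.
\item For every smooth section $\zeta$ there is a holomorphic section $s'$ with $\|s'-\zeta\|^2\le a^{n-1}\int|\dbar\zeta|^2_{\hat t}\,dV_{\hat t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{norm} and $R\ge-A$. Put $w=e^{an\tau}|s|_t^2$ and $v=\log w$. By \eqref{norm}, $\Box v=0$ and $\ddbar v=-\Theta$ where $s\ne0$. Hence $\Box w=-e^{an\tau}|\nabla s|_t^2\le0$, and \eqref{duh} and \eqref{heat} complete the proof of (1).

For (2), let $\|s\|_\infty=1$, $p=|\partial v|^2$ and $\xi=|\nabla\nabla v|$. We have $\Box p=-\xi^2-|\Theta|^2$ and $|\partial p|\le\sqrt p\,(\xi+|\Theta|)$, so
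$$\Box\log(a+p)\le\frac{-a\xi^2+2p\,\xi|\Theta|}{(a+p)^2}\le\frac{|\Theta|^2}{a}.$$
The function $z\mapsto\log(1+e^z)$ is convex with slope in $[0,1]$. Therefore
$$Q=\log\big(1+w(1+p/a)\big)=\log\big(1+e^{an\tau}(|s|_t^2+a^{-1}|\nabla s|_t^2)\big)$$
satisfies $\Box Q\le|\Theta|^2/a\le2an+2a\tau^2|\Ric|^2$. As $Q$ is smooth, this holds on all of $X$. By \eqref{duh} for $w$, we have $\int_0^{1/a}\!\int|\nabla s|_t^2\,d\nu_\tau d\tau\le C$. Hence $\int Q\,d\nu_\sigma\le C$ for some $\sigma\le1/a$. Now \eqref{duh} and \eqref{ric} give $Q(x,t_*)\le C$.

For (3), let $\omega_*=\omega(t_*)$ and $\Gamma=\int_t^{t_*}(t_*-t')(R+A)\,dt'\ge0$. Then $\ddbar\Gamma=\omega-\tau\Ric-\omega_*$, so $\Box\Gamma=\tr_\omega\omega_*-n-A\tau$. Since $\Gamma$ vanishes at $t_*$, \eqref{duh} yields
$$\int_0^\sigma\!\!\int\tr_\omega\omega_*\,d\nu_\tau\,d\tau\le C\sigma.$$
By (2), the time-independent function $|s|^2$ satisfies $\ddbar|s|^2\le Ca\|s\|_\infty^2\,\omega_*$. Applying \eqref{duh} to it and using (1) proves (3).

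Finally, by \eqref{norm} the bundle $aL+(b-1)K$ has curvature $a\omega(\hat t)$ at time $\hat t$. So (4) is H\"ormander's estimate for $(n,0)$-forms with values in this bundle.
\end{proof}

We use the following part of Bamler's structure theory \cite[Section 2, especially Theorem 2.18]{B3}.

\begin{theorem}\label{bam}
Consider pointed compact Ricci flows of real dimension $2n$ on $[-T_i,0]$, with $T_i\to\infty$. Suppose that $\mathcal N_i(\tau)$ converges for every $\tau>0$ to the same finite constant $W$. Then a subsequence, together with the potentials $f_i$, converges smoothly on compact subsets of a Ricci flow spacetime $\mathcal M\times(-\infty,0)$. Here $\mathcal M$ is connected, possibly incomplete, the slice at time $-\tau$ is $(\mathcal M,\tau g_{\mathcal M},f_{\mathcal M})$, and
$$\Ric+\nabla^2f=\frac g{2\tau},\qquad f-W=\tau(R+|\nabla f|^2),\qquad\partial_tf=|\nabla f|^2,\qquad\nu_\tau(\mathcal M)=1,$$
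where $\partial_t$ is the time vector field of the spacetime. The singular set of the completion of $\mathcal M$ has Minkowski codimension at least four. In particular there are cutoff functions $\chi\in C_c^\infty(\mathcal M)$, equal to $1$ on any given compact set, with $\int|\nabla\chi|^2d\nu_1$ arbitrarily small.
\end{theorem}

We also need two elementary facts about unitary line bundles on a fixed compact manifold with boundary. If the curvature is small, its periods vanish, and so the connection differs from a flat one by a $1$-form bounded by a constant times the curvature, in suitable $C^j$ norms. Also, flat connections modulo gauge form a compact group. Hence for every $\epsilon>0$ there is $M_0$ such that some power $j\le M_0$ of any flat bundle has a unit section with connection form smaller than $\epsilon$. This use of holonomy comes from \cite{DS}.

\begin{proposition}\label{key}
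There is an integer $M=M(n,A)$ with the following property. For all $x\in X$ and all integers $q\ge M$ and $l\ge1$, there are integers $k\in[2,M]$ and $m\in[q/M,q/2]$, and sections
$$s_\pm\in H^0\big(X,kl(qL+K)\pm mL\big),\qquad\|s_\pm\|\le1,\qquad|s_+s_-|(x)\ge1/M.$$
\end{proposition}

\begin{proof}
Suppose that the statement fails with $M=i$ for data $(X_i,x_i,q_i,l_i)$, where $q_i\ge i$. All diagonal choices below are made so slowly that $k_i\le i$ and $m_i\ge q_i/i$.

\emph{Step 1.} Take $(x_i,1/q_i)$ as base points. Along a subsequence, the functions $\mathcal N_i(\tau/l_iq_i)$ converge on $(0,1]$ to a bounded monotone function. Let $W$ be its limit at $0$. If $k_i\to\infty$ slowly, the flows rescaled by $a_i=k_il_iq_i$ satisfy the hypothesis of Theorem \ref{bam}. The complex structures are parallel, so they subconverge too. In the rest of the proof, $\omega$, $R$, $\tau$ and $\partial_t$ refer to the rescaled flows.

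On $D_i=k_il_i(q_iL_i+K)$ consider the metric $\hat h_i=e^{\tau(f_i-W)}|\cdot|_t^2$. By \eqref{norm}, its curvature and logarithmic time derivative are
$$\omega-\tau(\Ric+\ddbar f_i),\qquad\tau R-(f_i-W)+\tau\partial_tf_i .$$
Both tend to zero smoothly on compact sets, by the soliton identities. The Chern connections on the slices, together with $\partial_t+\frac12\partial_t\log\hat h_i$, define a unitary connection over spacetime whose curvature tends to zero. So $D_i$ subconverges modulo gauge to a flat bundle, with holonomy $\varrho:H_1(\mathcal M,\mathbb Z)\to U(1)$.

Replacing $k_i$ by $jk_i$, for a fixed $j$, leaves the limit flow unchanged by self-similarity, and replaces $\varrho$ by $\varrho^j$. The character group is compact, so some sequence of positive powers of $\varrho$ tends to $1$. After a diagonal choice we may therefore assume that $D_i$ has $\hat h_i$-unit sections $e_i$, defined on an exhaustion of spacetime, whose connection forms tend to zero smoothly on compact sets.

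\emph{Step 2.} Fix a compact domain of spacetime. On it the original time is $(1+o(1))/q_i$. By \eqref{G}, the curvature and the logarithmic time derivative of $he^{-G}$ are $O(1/q_i)$ there, with all derivatives. Thus the spacetime connection of $L_i$ is within $O(1/q_i)$ of a flat one. Given $\epsilon$, apply the second fact above to the power $\lfloor\epsilon q_i/M_0\rfloor$ of this flat bundle. For large $i$ we obtain $m\in[\epsilon q_i/2M_0,\epsilon q_i]$ and a unit section of $mL_i$ with connection form $O(\epsilon)$. A diagonal choice now gives integers $m_i$ with $m_i/q_i\to0$, and unit sections $e_i'$ of $m_iL_i$ whose connection forms tend to zero.

\emph{Step 3.} The times $\hat t$ of the bundles $D_i\pm m_iL_i$ correspond to
$$\tau=\frac{1\pm m_i/q_i}{1\pm m_i/a_i}\longrightarrow1 .$$
On these slices take $\zeta_\pm=\chi_i\,e_i\otimes(e_i')^{\pm1}$, where the cutoffs $\chi_i$ exhaust $\mathcal M$ slowly and $\int|\nabla\chi_i|^2d\nu_1\to0$. We have $|\zeta_\pm|_t^2=\chi_i^2e^{-\tau(f_i-W)}$ and $W\le0$. So $\|\zeta_\pm\|\le C$, and the right side of Lemma \ref{sec}(4) tends to zero. We obtain holomorphic sections $s_\pm$ with $\|s_\pm-\zeta_\pm\|\to0$.

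By Lemma \ref{sec}(1), the functions $u_\pm=s_\pm/(e_i\otimes(e_i')^{\pm1})$ are locally bounded on spacetime. They satisfy $\dbar u_\pm=o(1)u_\pm$ and $\partial_tu_\pm=o(1)u_\pm$. So they subconverge to functions which are holomorphic on slices, constant along $\partial_t$, and equal to $1$ at $\tau=1$. The set of slices on which such a function is identically $1$ is closed, and it is open by the identity theorem. Hence $u_\pm\to1$ everywhere.

The section $s=s_+s_-$ of $2D_i$ therefore satisfies $|s|_t^2\to e^{-2\tau(f-W)}$. Also $\|s\|_\infty\le C$ by Lemma \ref{sec}(1). Lemma \ref{sec}(3) gives
$$\liminf_i|s|^2(x_i)\ge\int_{\mathcal M}e^{-2\tau(f_{\mathcal M}-W)}d\nu_1-C\tau,$$
and the right side tends to $1$ as $\tau\to0$. After dividing $s_\pm$ by a uniform constant, we contradict the choice of the data.
\end{proof}

Put $k_0=2\cdot M!$ and $E_q=k_0(qL+K)$.

\begin{corollary}\label{int}
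There is $t_0>0$ such that, for all $x\in X$ and $t\le10t_0$,
\begin{equation}\label{intR}
\int_{t/2}^t|R(x,t')|\,dt'\le C,\qquad|G(x,t)|\le Ct .
\end{equation}
Moreover, the Bergman function estimate of Theorem \ref{main2} holds.
\end{corollary}

\begin{proof}
Take $l=1$ in Proposition \ref{key}. We have $|s_+s_-|=|s_+|_{1/q}|s_-|_{1/q}$ and $|s_+|_{1/q}\le C$. Hence $|s_-|_{1/q}(x)\ge c$, while $|s_-|\le C$. By \eqref{norm},
$$\int_{1/q}^{k/(kq-m)}\big(k-(kq-m)t\big)R(x,t)\,dt\le C .$$
The weight is nonnegative, and it is at least $1/(2M)$ for $0\le t-1/q\le1/(2M^2q)$. Since $R\ge-A$, the integral of $|R|$ over the latter interval is bounded. For small $t$, a bounded number of such intervals cover $[t/2,t]$. This proves the first inequality, and the second follows by dyadic summation.

For general $l$, put $s=(s_+s_-)^{M!/k}\in H^0(X,lE_q)$. Then $|s|(x)\ge c$ and $|s|\le C|s_+|_{1/q}$. On any $aL+bK$ we have $\partial_t\log(|\cdot|_t^2dV_t)=(a\tau-1)R$. By \eqref{intR}, changing the time by $O(1/a)$ within $[1/(3q),2/q]$ therefore changes $L^2$ norms by a bounded factor. It follows that $(lq)^n\int|s|^2dV_{1/q}\le C$, which gives the lower bound. The same comparison and Lemma \ref{sec}(1) give the upper bound.
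\end{proof}

An orthonormal basis $\{s_\alpha\}$ of $H^0(X,lE_q)$ for $\|\cdot\|$ defines a map to projective space and a Fubini-Study metric on $lE_q$. Let $\theta_{q,l}$ be the curvature of this metric. The next lemma follows the maximum principle arguments of \cite{ST}, and it completes the proof of Theorem \ref{main2} after decreasing $t_0$.

\begin{lemma}\label{schwarz}
Let $q\ge1/t_0$. For $t\in[1/(9q),10/q]$, the Fubini-Study metric on $lE_q$ is equivalent to $|\cdot|_t$ with a constant $C(l)$, and $\theta_{q,l}\le C(l)\,q\,\omega(t)$. Moreover $R\le Cq$ for $t\in[1/(4q),1/(2q)]$.
\end{lemma}

\begin{proof}
Rescale the flow by $q$. Put $v=-\log\sum|s_\alpha|_t^2$ and $S=\tr_\omega\theta_{q,l}$, and let constants depend on $l$. By Corollary \ref{int} and \eqref{norm}, $|v|\le C$ for $t\in[1/10,10]$. This is the first claim. We also have
$$\ddbar v=k_0l\big(\omega-(1-t)\Ric\big)-\theta_{q,l},\qquad\Box v=S-k_0ln .$$
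The parabolic Schwarz lemma gives $\Box S\le CS^2-|\partial S|^2/S$. For large $C'$ we get $\Box\big((t-\frac1{10})\log(1+S)-C'v\big)\le C$. Hence $S\le C$ for $t\ge1/9$.

Now take $l=1$ and $t\in[1/9,1/2]$. Then
$$\Box S\le C-c|\partial S|^2,\qquad\Box v^2\le C-2|\partial v|^2,\qquad\Box|\partial v|^2\le-|\partial\dbar v|^2+|\partial S|^2+|\partial v|^2 .$$
The maximum principle for $(t-\frac19)|\partial v|^2+C'(S+v^2)$ bounds $|\partial v|$ for $t\ge1/8$. Since $1-t\ge1/2$, we have $|\Ric|^2\le C|\partial\dbar v|^2+C$. So for suitable constants, $H=R+C_1|\partial v|^2+C_2S$ satisfies $\Box H\le C-|\Ric|^2\le C-cH^2$ for $t\ge1/8$. Thus $H\le C$ on $[1/4,1/2]$.
\end{proof}

\section{Proof of Theorem \ref{main1}}

The Sobolev inequality and Jensen's inequality bound $\mu(g,\tau)$ from below, as in \cite[Lemma 2.1]{GPSS}. So Section 2 applies. Let $d_t$ and $B_t$ denote distances and balls for $g(t)$. Let $r(x,t)$ be the largest $r\le1$ such that $|Rm|\le r^{-2}$ on $B_t(x,r)$. This function is $1$-Lipschitz in $x$.

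By Theorem \ref{main2}, the theory of Ricci flows with bounded scalar curvature applies at the scale $\sqrt t$. From \cite{P,BZ,B1} we use Gaussian heat kernel bounds, backward pseudolocality, and the estimates
\begin{equation}\label{vol}
c\rho^{2n}\le\Vol_tB_t(x,\rho)\le C\rho^{2n},\qquad\Vol_t\big(B_t(x,\sqrt t)\cap\{r(\cdot,t)<\epsilon\sqrt t\}\big)\le C(p)\,\epsilon^pt^n
\end{equation}
for $\rho\le\sqrt t$, $\epsilon\le1$ and $p<4$. We also use the compactness theorem of \cite{B1}. It says that the slices at a fixed time $t>0$ subconverge in the Gromov-Hausdorff topology, and smoothly on the regular set, where $r$ has a positive limit. This set is connected, and its complement has Minkowski codimension at least four.

The heat flow preserves Lipschitz constants. By the Gaussian bound, it changes a $1$-Lipschitz function by at most $C\sqrt t$ between the times $t/2$ and $t$. Applied to distance functions, this gives $d_{t/2}\le d_t+C\sqrt t$; compare \cite{JS}. Summing, we obtain
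\begin{equation}\label{dist}
d_0\le d_t+C\sqrt t .
\end{equation}

Since $3E_q-E_{3q}=2k_0K$ and $E_{3q}-E_q=2k_0qL$, the Fubini-Study metrics on $E_q$ and $E_{3q}$ define a volume form $\Omega_q$ and a metric on $L$. Their curvatures are
$$\Ric(\Omega_q)=\frac{\theta_{3q,1}-3\theta_{q,1}}{2k_0},\qquad\vartheta_q=\frac{\theta_{3q,1}-\theta_{q,1}}{2k_0q}.$$
Lemma \ref{schwarz} and \eqref{intR} show that
\begin{equation}\label{C0}
c\,\Omega_q\le dV_t\le C\,\Omega_q\quad\text{for }\tfrac1{9q}\le t\le\tfrac3q,\qquad\omega(0)=\vartheta_q+\ddbar u\quad\text{with }|u|\le C .
\end{equation}

\begin{lemma}\label{persist}
Let $t=1/q\le t_0$ and $0<\epsilon\le1$.
\begin{enumerate}
\item If $l\ge l(\epsilon)$, the map defined by $lE_q$ sends points with $d_t(x,x')\ge\epsilon\sqrt t$ to points at Fubini-Study distance at least $c$.
\item If $r(y,t)\ge\epsilon\sqrt t$, then on $B_t(y,\epsilon\sqrt t/4)$ the metrics $qg(t')$, $t'\in[t/2,2t]$, are equivalent to $qg(t)$ and bounded with all derivatives. The constants depend on $\epsilon$. In particular $r(y,t')\ge c(\epsilon)\sqrt t$.
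\end{enumerate}
\end{lemma}

\begin{proof}
We have $\Ric(\Omega_q)\ge-Cq\,\omega(t)$. Using the measure $\Omega_q$, H\"ormander's estimate therefore holds for $lE_q$ at the time $t$ itself, with constant $C/(lq)$, once $l\ge l_0(n,A)$.

(1) Take $s\in H^0(X,lE_q)$ with $\|s\|=1$ and $|s|(x)\ge c$. Let $\chi$ be a Lipschitz cutoff equal to $1$ on $B_t(x,\epsilon\sqrt t/4)$ and supported in $B_t(x,\epsilon\sqrt t/2)$. There is a holomorphic $s'$ with $\|s'-\chi s\|\le C/(\epsilon\sqrt l)$. By Lemma \ref{sec}(2) and \eqref{vol}, both $|s'-s|(x)$ and $|s'|(x')$ tend to zero uniformly as $l\to\infty$. The Bergman function estimate gives the claim.

(2) By backward pseudolocality and Shi's estimates, $qg(t)$ has bounded geometry on $B_t(y,\epsilon\sqrt t/2)$. So each point $x$ of this ball is the centre of holomorphic coordinates $z$ of uniform size. Take $s$ as in (1), and apply H\"ormander's estimate to a cutoff of $z_\alpha s$, using a cutoff of $(n+1)\log|z|^2$ as an additional weight. For some $l=l(\epsilon)$ this gives sections $s_\alpha$ with $\|s_\alpha\|\le C(\epsilon)$, $s_\alpha(x)=0$ and $d(s_\alpha/s)=dz_\alpha$ at $x$. Thus $\theta_{q,l}\ge c(\epsilon)q\,\omega(t)$ on the ball.

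Lemma \ref{schwarz} now gives $\omega(t')\ge c(\epsilon)\omega(t)$ there, for $t'\in[t/4,2t]$. The volume forms are equivalent by \eqref{intR}, so the metrics are equivalent. The interior estimates of \cite{SW} bound their derivatives.
\end{proof}

We now consider the sequence of Theorem \ref{main1}, and pass to subsequences freely. Fix $q\ge1/t_0$ and put $t_*=1/(2q)$. We call the times $2^{-j}t_*$, $j\ge0$, dyadic. The construction of $Y$ follows \cite{DS}.

\begin{proposition}\label{alg}
There are a flat family $\mathcal Y\subset\PP^N\times T$ over an algebraic set $T$, and points $o_i\to o$ of $T$ with fibres $X_i$ and $Y$, such that:
\begin{enumerate}
\item $E_q$ and $E_{3q}$, with their Fubini-Study metrics, are restrictions of bundles $\mathcal E_q$ and $\mathcal E_{3q}$ pulled back by morphisms from $\mathcal Y$ to projective spaces.
\item $Y$ is normal with log terminal singularities, and $2k_0K_Y=(3\mathcal E_q-\mathcal E_{3q})|_Y$.
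\item If $y_i,y_i'\in X_i$ have the same limit $y\in Y$, then $d_t(y_i,y_i')\to0$ for every dyadic $t$ and for $t=0$. If $\limsup r(y_i,t_*)>0$, then $y\in Y_{reg}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The slices at time $t_*$ have bounded volume, hence bounded diameter by \eqref{vol}. Let $Z_*$ be their limit, with regular set $\mathcal R$. The bundles $E=2l_0E_{2q}$ converge on $\mathcal R$ modulo gauge. Let $H_l$ be the space of bounded holomorphic sections of the $l$-th power of the limit, for $l\ge1$, and put $H_0=\mathbb C$.

By Lemma \ref{sec}(1) and \eqref{vol}, no $L^2$ mass of holomorphic sections is lost at the singular set. By cutoff functions and H\"ormander's estimate, every element of $H_l$ is a limit of sections on $X_i$. So $\dim H_l=h^0(X_i,lE)$ for large $i$. By Kodaira vanishing these numbers are the values of the Hilbert polynomial, which is therefore eventually independent of $i$.

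The ring $\mathbf H=\bigoplus H_l$ is a domain because $\mathcal R$ is connected. It is integrally closed, because a meromorphic section satisfying a monic equation with bounded coefficients is bounded.

We show that $\mathbf H$ is finitely generated. The space $H_1$ defines a Lipschitz map on $Z_*$, whose image has Hausdorff dimension at most $2n$. Hence generic $s_0,\dots,s_n\in H_1$ have no common zero on $Z_*$. Their approximations define finite maps $X_i\to\PP^n$ of degree $E^n$. A section on $X_i$ satisfies a monic equation of this degree, whose coefficients are polynomials in the $s_\alpha$ bounded in terms of its supremum. In the limit, each homogeneous element of $\mathbf H$ is integral of degree at most $E^n$ over $\mathbb C[s_0,\dots,s_n]$. So the extension of fraction fields is finite, and $\mathbf H$ is a finite module by Noether's theorem.

Replace $E$ by a multiple such that $\mathbf H$ is generated in degree one. By Castelnuovo-Mumford regularity we may also assume that $E$ is very ample on every $X_i$. The multiplication maps $\mathrm{Sym}^lH^0(X_i,E)\to H^0(X_i,lE)$ converge to surjections, so their kernels converge. Thus $X_i\subset\PP^N$ converges in the Hilbert scheme to the normal variety $Y=\mathrm{Proj}\,\mathbf H$.

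The embeddings converge to a Lipschitz surjection $Z_*\to Y$. It is injective by Lemma \ref{persist}(1), hence a homeomorphism. By normality it maps $\mathcal R$ biholomorphically into $Y_{reg}$. This proves the last claim in (3), and the first claim for $t=t_*$. By Lemma \ref{schwarz}, the maps which separate points at time $t/2$ are uniformly Lipschitz for $d_t$. So the first claim follows for all dyadic $t$ by induction, and for $t=0$ by \eqref{dist}.

The bundle $E$ is a multiple of $E_q+E_{3q}=2E_{2q}$. Hence the pair of maps defined by $E_q$ and $E_{3q}$, followed by a Segre-Veronese embedding, is a linear projection $P_i$ of $X_i\subset\PP^N$. By Lemma \ref{schwarz} the matrices $P_i$ are bounded, and $|P_iz|\ge c|z|$ on $X_i$ uniformly in $i$. So $P_i\to P$, and the centre of $P$ misses $Y$. Let $T$ be a small Zariski neighbourhood of $o=(Y,P)$ in the Zariski closure of the points $o_i=(X_i,P_i)$, and let $\mathcal Y$ be the universal family. The projections define a morphism on $\mathcal Y$. It takes values in the Segre-Veronese variety, because the $X_i$ are Zariski dense in $\mathcal Y$. This proves (1).

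Near $y\in Y$, take coordinate sections $s$ of $\mathcal E_q$ and $s'$ of $\mathcal E_{3q}$ which do not vanish at $y$. On $X_i$, the quotient $s^3/s'$ is a $2k_0$-canonical form whose $g(t_*)$-norm is bounded above and below. These forms have bounded $L^{1/k_0}$ norm, so they subconverge on $Y_{reg}$ near $y$ to a form of finite $L^{1/k_0}$ norm. The limit has no zero on $\mathcal R$, whose complement is too small to contain a divisor. So it has no zero at all. This proves (2).
\end{proof}

By (3), the distances $d_0$ subconverge to a continuous pseudo-distance on $Y$. Let $\pi:Y\to Z$ be the metric quotient. Then $Z$ is the Gromov-Hausdorff limit of $(X_i,\omega_i)$.

Put $\mathcal L=\mathcal E_{3q}-\mathcal E_q$ and $L_Y=\mathcal L|_Y/(2k_0q)$. The potentials $u$ in \eqref{C0} subconverge in $L^1_{loc}(Y_{reg})$ to a bounded $\vartheta_q$-plurisubharmonic function, which extends to $Y$ by normality. So $2\pi c_1(L_Y)$ contains a positive current with bounded potentials, and $L_Y$ is nef. It is big because $L_Y^n=L_i^n>0$.

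To obtain estimates at $t=0$ we need a barrier on the whole family. It is provided by a relative form of Nakamaye's theorem. The induction is modelled on \cite{Bi}.

\begin{lemma}\label{nak}
Let $\mathcal E=\mathcal O_{\mathcal Y}(1)$ and $y\in Y\setminus\Null(L_Y)$. For some $\lambda>0$, the bundle $\lambda\mathcal L-\mathcal E$ has a section over a neighbourhood of $o$ which does not vanish at $y$.
\end{lemma}

\begin{proof}
We work over the local ring of $T$ at $o$, and prove the claim for each closed subscheme $V\ni y$ of $\mathcal Y$ by noetherian induction. If the claim holds for $\lambda$, it holds for all multiples of $\lambda$.

Let $V_1$ be a reduced irreducible component of $V$ through $y$. The bundle $\mathcal L$ is nef on the generic fibre of $V_1$ over its image, since it is nef on $Y$. Along a general curve in $V_1$ through $y$, the general fibre specializes to an effective cycle in $Y$ with a component through $y$. Hence $\mathcal L$ has positive top self-intersection on the generic fibre, and is big there.

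For some $b$ there is an injection $\mathcal O_{V_1}(-b\mathcal E)\to\mathcal O_V$. By Fujita's vanishing theorem over a noetherian ring \cite[Theorem 1.5]{Ke}, there is $e\ge1$ such that $H^1(V_1,(e-1)\mathcal E+\lambda\mathcal L)=0$ for all $\lambda\ge0$. By bigness, some $\lambda_0\mathcal L-(b+e)\mathcal E$ has a nonzero section on $V_1$. We obtain an injection
$$\mathcal O_{V_1}(e\mathcal E-\lambda_0\mathcal L)\longrightarrow\mathcal O_V,$$
whose image is the ideal of a subscheme $V'\subsetneq V$. If $y\notin V'$, this map gives a section of $\lambda_0\mathcal L-e\mathcal E$ on $V$ which is nonzero at $y$, and we multiply it by a section of $(e-1)\mathcal E$. If $y\in V'$, the vanishing shows that all sections of $\lambda\mathcal L-\mathcal E$ extend from $V'$ to $V$ for $\lambda\ge\lambda_0$, and the induction hypothesis applies.
\end{proof}

In the next proposition $\omega=\omega_i$ is the initial metric, $\theta$ is the Fubini-Study form of $X_i\subset\PP^N$, and $\Omega=\Omega_q$. Constants may depend on $y$ and on the family, but not on $i$. The proof adapts the estimates of Chen-Cheng \cite{CC}; for a Chern-Lu version of them see also \cite{PT}.

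\begin{proposition}\label{ell}
Each $y\in Y\setminus\Null(L_Y)$ has a neighbourhood $U$ in $\PP^N$ such that
$$F=\log(dV/\Omega),\qquad|\partial F|_\omega,\qquad S=\tr_\omega\theta$$
are bounded on $X_i\cap U$, uniformly in $i$.
\end{proposition}

\begin{proof}
We have $\Ric(\omega)=\Ric(\Omega)-\ddbar F$ and $-C\theta\le\Ric(\Omega)\le C\theta$. Thus $|\Delta F|\le C(1+S)$. Also $F\ge-C$, by \eqref{C0} and $R\ge-A$ along the flow.

Let $s$ be the section from Lemma \ref{nak}, measured with the Fubini-Study metrics. With $\lambda'=2k_0q\lambda$ and $u$ as in \eqref{C0}, put $\beta=\log|s|^2-\lambda'u$. Then $\beta\le C$ on $X_i$, $\beta\ge-C$ near $y$, and
$$\ddbar\beta=\theta-\lambda'\omega\qquad\text{where }s\ne0 .$$

\emph{Step 1: the upper bound for $F$.} The number $L^{n-1}\cdot(K+(n+1)L)$ is bounded, since $R\ge-A$. The Khovanskii-Teissier inequalities for the nef classes $L$ and $K+(n+1)L$ then bound all the numbers $L^{n-j}\cdot K^j$. So
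\begin{equation}\label{poly}
\Vol_t(X)\text{ is a polynomial in $t$ with coefficients bounded by }C(n,A).
\end{equation}
The measure $e^{At}dV_0-dV_t$ is thus nonnegative, of mass at most $Ct$. Hence $\Vol_0\{dV_0>2\,dV_t\}\le Ct$. Taking $t=2^{-j}t_*$ and using \eqref{intR}, we get $\Vol_0\{F>C(j+1)\}\le C2^{-j}$. Therefore $\int F_+\,dV\le C$.

For large $C_1$ we have $\Delta(F+C_1\beta)_+\ge-C$ weakly on $X_i$. Moser iteration with the Sobolev inequality gives $F+C_1\beta\le C$. So $F$ is bounded near $y$.

\emph{Step 2: $L^p$ bounds for $S$.} Put $\psi=C_1\beta-F$. Then $\psi\le C$, and $\Delta\psi\ge S-C$ if $C_1$ is large. Let $B=\omega-\theta/S$. We have $0\le B\le\omega$, and $SB$ is divergence free because $\theta$ is closed. The Chern-Lu inequality gives
\begin{equation}\label{CL}
\Delta\log S\ge-\langle\ddbar F,\theta/S\rangle-CS\ge\Delta\psi-\langle\ddbar\psi,B\rangle-CS .
\end{equation}
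Fix $p\ge2$, and put $P=Se^{\alpha\psi}$ with $\alpha\ge p$ large. Then
$$\Delta\log P\ge-\langle\ddbar\psi,B\rangle+S-C(\alpha).$$
We multiply by $P^p$ and integrate. Integration by parts is allowed because $P$ vanishes to high order along $s=0$. The left side gives $-p\int P^p|\partial\log P|^2$. Since $SB$ is divergence free and $\log(P^p/S)=(p-1)\log P+\alpha\psi$,
$$-\int P^p\langle\ddbar\psi,B\rangle=\mathrm{Re}\int P^pB\big(\partial\psi,(p-1)\partial\log P+\alpha\,\partial\psi\big)\ge-\frac{(p-1)^2}{4\alpha}\int P^p|\partial\log P|^2 .$$
Hence $\int P^pS\le C(\alpha)\int P^p$. As $P\le C(\alpha)S$, H\"older's inequality bounds $\int P^{p+1}$. By Step 1, $\psi$ is bounded near $y$. So $S$ is bounded in every $L^p$ near $y$.

\emph{Step 3: pointwise bounds.} Put $Q=|\partial F|^2$. Bochner's formula gives
$$e^{-F/2}\Delta(e^{F/2}Q)=\big|F_{jk}+\tfrac12F_jF_k\big|^2+|\partial\dbar F|^2+\Ric(\Omega)(\partial F,\partial F)+\tfrac12Q\Delta F+2\,\mathrm{Re}\langle\partial\Delta F,\partial F\rangle .$$
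By \eqref{CL}, $\Delta\log(1+S)\ge-|\partial\dbar F|-CS$. So near $y$ the function $H=1+e^{F/2}Q+\log(1+S)$ satisfies
$$\Delta H\ge-C(1+S)H+2e^{F/2}\,\mathrm{Re}\langle\partial\Delta F,\partial F\rangle .$$
Let $\eta$ be a cutoff function on $\PP^N$ supported near $y$, so that $|\partial\eta|^2\le C\|\eta\|_{C^1}^2S$. Multiply by $\eta^2H^{p-1}$, move the derivative off $\Delta F$ by parts, and use $|\Delta F|\le C(1+S)$. For $p\ge2$ this gives
$$\int|\partial(\eta H^{p/2})|^2\le Cp^2\|\eta\|^2_{C^1}\int_{\mathrm{supp}\,\eta}(1+S)^2H^p\le Cp^2\|\eta\|^2_{C^1}\|H^p\|_{L^{2n/(2n-1)}(\mathrm{supp}\,\eta)},$$
where Step 2 is used with the fixed exponent $4n$. Since $2n/(2n-1)<n/(n-1)$, Moser iteration bounds $H$ on a smaller neighbourhood by its local $L^1$ norm. That norm is bounded, as one sees by testing $|\Delta F|\le C(1+S)$ against $\eta^2F$.
\end{proof}

It remains to estimate the size of the singular set. The upper bound for the initial scalar curvature enters here a second time.

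\begin{lemma}\label{small}
For $\Lambda\ge2$ and $p<4$ there is a geometric sequence of dyadic times $t\to0$, independent of $i$, along which
$$b(t):=\Vol_t\{r(\cdot,t)<\Lambda\sqrt t\}\le C(\Lambda,p)\,t^{p/2}.$$
\end{lemma}

\begin{proof}
Let $w$ solve $\Box w=0$ with $w(0)=R(0)$. Then $|w|\le A$ and $w\le R$. By \eqref{poly}, the function $\int R\,dV_t=-\frac d{dt}\Vol_t(X)$ is bounded and Lipschitz in $t$. In particular $\int|R|\,dV_t\le C$, so $\frac d{dt}\int w\,dV_t=-\int wR\,dV_t$ is bounded. Therefore
\begin{equation}\label{L1}
\int(R-A)_+\,dV_t\le\int(R-w)\,dV_t\le Ct .
\end{equation}
The measure $\mathfrak m=\int_0^t(R-A)_+\,dV_{t'}\,dt'$ on $X$ thus has mass at most $Ct^2$. For $t'\le t$ we have $dV_{t'}\le C(dV_t+\mathfrak m)$.

Let $\kappa$ be a power of $1/2$ with $\epsilon=2\Lambda\sqrt\kappa\le1$. We claim that there is $\delta>0$ such that, for dyadic $t\le\delta$,
$$r(y,t)\ge\epsilon\sqrt t\quad\text{and}\quad\mathfrak m(B_t(y,\sqrt t))\le\delta t^n\qquad\Longrightarrow\qquad r(y,\kappa t)\ge\Lambda\sqrt{\kappa t}.$$
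Otherwise take counterexamples with $\delta\to0$, rescaled so that $t=1$. Repeated use of Lemma \ref{persist}(2) gives a smooth limit flow on $B_1(y,\epsilon)\times[\kappa,1]$. It has $R\ge0$ and $\iint R=0$. Hence $R=0$ and $|\Ric|^2=\Box R=0$, so the limit is static. Then $r(y,\kappa)\ge\epsilon/2$ far along the sequence, a contradiction.

By Fubini's theorem and \eqref{vol}, the second hypothesis fails on a set of volume at most $Ct^2/\delta$ at time $t$. In the set where the first hypothesis fails, take a maximal $\sqrt t$-separated subset. The balls of radius $\sqrt t/2$ about its points are disjoint and lie in $\{r<\Lambda\sqrt t\}$, so there are at most $Cb(t)t^{-n}$ of them. For $p<p'<4$, \eqref{vol} now gives
$$b(\kappa t)\le C(\Lambda,p')\,\kappa^{p'/2}\,b(t)+C(\Lambda,\kappa)\,t^2 .$$
Choose $\kappa$ so that the first coefficient is at most $\kappa^{p/2}/2$, and iterate.
\end{proof}

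\begin{lemma}\label{good}
There is $\Lambda=\Lambda(n,A)$ with the following property. If $y_i\to y\in Y$, and $r(y_i,t)\ge\Lambda\sqrt t$ for some small dyadic $t$ and infinitely many $i$, then $y\in Y_{reg}\setminus\Null(L_Y)$.
\end{lemma}

\begin{proof}
Repeated use of Lemma \ref{persist}(2) bounds $r(y_i,t_*)$ from below, and shows that $g(t)$ and $g(t_*)$ are uniformly equivalent near $y_i$. So $y\in Y_{reg}$ by Proposition \ref{alg}.

By Perelman's non-collapsing theorem, the injectivity radius of $g(t)$ at $y_i$ is at least $c\Lambda\sqrt t$. So there is a function $0\le\chi\le1$, compactly supported in $B_t(y_i,\Lambda\sqrt t)$ and equal to $1$ on $B_t(y_i,c'\Lambda\sqrt t)$, with $|\nabla^2\chi|\le C/(\Lambda^2t)$. By \eqref{intR} we have $|G|<C_0t$. Consider the current equal to
$$\omega(t)+t\,\Ric(\omega(t))+\ddbar\max\{-G,\;C_0t(3\chi-1)\}$$
on this ball. By \eqref{G} it agrees with $\omega(0)$ where $\chi=0$, so it extends to $X_i$. For large $\Lambda$ it is positive, and it dominates $\omega(t)/2$ where $\chi=1$. Its potential with respect to $\vartheta_q$ is uniformly bounded.

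In the limit we obtain a positive current in $2\pi c_1(L_Y)$, with bounded potentials, which dominates a K\"ahler form near $y$. Integrating its top power over any subvariety $V$ through $y$ gives $L_Y^{\dim V}\cdot V>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Put $Y^\circ=Y_{reg}\setminus\Null(L_Y)$ and $\Sigma=\pi(Y\setminus Y^\circ)$. Near any $y\notin\Null(L_Y)$, Proposition \ref{ell} gives $\omega_i\ge c\,\theta$. So $y$ has positive pseudo-distance from every other point of $Y$. Since $Y$ is compact, $\pi$ maps $Y\setminus\Null(L_Y)$ homeomorphically onto an open set, and $\pi(Y^\circ)=Z\setminus\Sigma$.

Near a point of $Y^\circ$ the family $\mathcal Y$ is a holomorphic product. By the proof of Proposition \ref{alg}(2), the forms $\Omega$ converge there smoothly to a positive volume form. By Proposition \ref{ell}, $\omega_i$ is uniformly equivalent to $\theta$ and $F$ is uniformly Lipschitz. So the potentials are bounded in $C^{2,\alpha}$ for some $\alpha>0$ \cite{W}. As $\Delta F$ is bounded, $F$ is bounded in every $W^{2,p}$. Schauder estimates then bound $\omega_i$ in $C^{1,\alpha}$ for all $\alpha<1$. If $\omega_i$ is extremal, the holomorphic fields $\nabla^{1,0}R$ are locally bounded as distributions, hence bounded with all derivatives. Bootstrapping gives smooth convergence. This proves (2) and (3).

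For (1), take $\Lambda\ge2$ as in Lemma \ref{good}, and let $t$ run through the times given by Lemma \ref{small} for $\Lambda+1$. By \eqref{vol}, the set $\{r(\cdot,t)<\Lambda\sqrt t\}\subset X_i$ is covered by $C(p)t^{p/2-n}$ balls of $d_t$-radius $\sqrt t$. By \eqref{dist}, these balls have $d_0$-diameter at most $C\sqrt t$. By Lemma \ref{good}, every sequence converging to a point of $Y\setminus Y^\circ$ eventually lies in this set. Hence $\Sigma$ is covered by $C(p)(\sqrt t)^{p-2n}$ balls of radius $C\sqrt t$. This holds along a geometric sequence of times for every $p<4$, which proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
The bundle $(3q-1)\mathcal E_q-(q-1)\mathcal E_{3q}$ is trivial on each $X_i$. By semicontinuity, it and its inverse have nonzero sections on the integral variety $Y$, so it is trivial there. By Proposition \ref{alg}(2) this means that $L_Y=-K_Y$. The ample bundle $(\mathcal E_q+\mathcal E_{3q})|_Y$ is then a positive multiple of $L_Y$. Hence $-K_Y$ is ample and $\Null(L_Y)$ is empty.
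\end{proof}

\section{Generalizations}

The construction of the limit variety does not require an upper bound for the scalar curvature.

\begin{proposition}
Let $(X_i,L_i,\omega_i)$ be polarized K\"ahler manifolds of dimension $n\ge2$ with
$$R\ge-A,\qquad L_i^n\le A,\qquad\mu(g_i,\tau)\ge-A\quad\text{for }0<\tau\le1.$$
A subsequence has a flat limit $Y$ with log terminal singularities, and converges in the Gromov-Hausdorff topology to a continuous image of $Y$. The forms $\omega_i$ converge weakly on $Y_{reg}$ to a current which extends to $Y$ with bounded local potentials. In particular, the diameters are bounded in terms of $n$ and $A$.
\end{proposition}

\begin{proof}
Section 2 uses only the first and third hypotheses. Proposition \ref{alg} and the two paragraphs following it use in addition only the volume bound. They give the limits. The diameter bound follows, because every such sequence has a subsequence with a compact limit.
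\end{proof}

The codimension four estimate fails in this generality. Smoothing a round sphere with two equal cone angles less than $2\pi$, and taking the product with $\PP^{n-1}$, produces limits which are singular along a divisor. In Theorem \ref{main1} such limits are excluded by \eqref{L1}.

\end{document}
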